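\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ball}{\mathbb{B}}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Hierarchy paths in the boundary of the curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S_{g,p}$ be an orientable surface of complexity $\xi=3g-3+p\ge 2$. We prove that any two points of the Gromov boundary of its curve graph are joined by a path in the boundary whose projection to every proper subsurface is a uniform unparametrized quasigeodesic. We also prove that for $k\le \xi-2$, every $k$-sphere in the boundary bounds a disc of comparable visual diameter, whose subsurface projections stay uniformly close to the convex hulls of those of the sphere. This answers a question, and proves a conjecture, of Alex Wright.
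\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,p}$ be a connected orientable surface with genus $g$ and $p$ punctures, and assume throughout that $\xi=3g-3+p\ge 2$. The \emph{curve graph} $\C=\C(S)$ has a vertex for each isotopy class of essential, non-peripheral simple closed curve, and an edge for each pair of classes with disjoint representatives. It is Gromov hyperbolic \cite{MM1}, and its boundary $\partial\C$ is the space of ending laminations on $S$ \cite{Kl}. The boundary carries two kinds of quantitative structure. Each curve $o$ determines a visual metric $\rho_o$, whose diameters we denote by $\diam_o$. Each proper subsurface $Y$ determines a projection $\pi_Y\colon\partial\C\to\C(Y)$ to the curve graph of $Y$.

After partial results of Leininger, Mj and Schleimer \cite{LS,LMS}, Gabai proved that $\partial\C$ is path connected and locally path connected \cite{G1}, and then that it is $(\xi-2)$-connected and locally $(\xi-2)$-connected \cite{G2}. Wright \cite{Wr} obtained a metric version of the first theorem: $\partial\C$ is \emph{linearly connected}. That is, there is a constant $L$ such that any two points $\lambda,\lambda'$ are joined by a path $\gamma$ with
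\[ \diam_o(\gamma)\le L\,\rho_o(\lambda,\lambda'). \]
See \cite{CT,Mu} for recent results of this kind in other settings.

Less is known about the projections. A lamination is \emph{cobounded} if its distance from a fixed marking in $\C(Y)$ is bounded independently of the proper subsurface $Y$. Chaika and Hensel proved that the cobounded laminations form a path connected set when $g\ge5$, or $g\ge2$ and $p\ge1$ \cite{CH1}. In high genus they later showed that two cobounded laminations are joined by a uniformly cobounded path, with a bound that depends on the endpoints \cite{CH2}.

Our aim is to control all of the projections of a path at once, for arbitrary endpoints and on every surface. We prove:

\begin{theorem}\label{paths}
There is a constant $D=D(g,p)$ with the following property. Any two distinct points of $\partial\C$ are joined by a path $\gamma\colon[0,1]\to\partial\C$ such that $\pi_Y\circ\gamma$ is an unparametrized $D$-quasigeodesic for every proper subsurface $Y$, annuli included. Moreover, $\gamma(s)$ is cobounded for $0<s<1$.
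\end{theorem}

The construction extends to discs. For $Q\subset\C(Y)$, write $\hull(Q)$ for the union of all geodesics with endpoints in $Q$.

\begin{theorem}\label{discs}
There is a constant $D=D(g,p)$ with the following property. Let $0\le k\le\xi-2$, let $o$ be a curve, and let $f\colon\Sph^k\to\partial\C$ be continuous and non-constant. Then $f$ has a continuous extension $F\colon\Ball^{k+1}\to\partial\C$ such that:
\begin{enumerate}
\item $\diam_o F(\Ball^{k+1})\le D\cdot\diam_o f(\Sph^k)$;
\item for every proper subsurface $Y$, the set $\pi_Y F(\Ball^{k+1})$ lies in the $D$-neighborhood of $\hull(\pi_Y f(\Sph^k))$;
\item $F(z)$ is cobounded for every interior point $z$.
\end{enumerate}
\end{theorem}

For punctured spheres the range of $k$ cannot be enlarged, because there $\pi_{\xi-1}(\partial\C)\neq0$ \cite{G2}. The constants come from compactness arguments, and we do not know whether they can be taken independent of the surface.

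Theorem \ref{paths} gives a positive answer to the following question \cite[Question 1.6]{Wr}:

\begin{question}[Wright]
For each surface with $\xi\ge2$, is there a $D$ such that any two points of $\partial\C$ are joined by a path in $\partial\C$ that projects to an unparametrized $D$-quasigeodesic in every proper subsurface?
\end{question}

Wright also conjectured that Gabai's higher connectivity theorem can be strengthened to linear higher connectivity \cite[\S1.3]{Wr}. We take this in its usual sense, that spheres bound discs of comparable diameter. Part (1) of Theorem \ref{discs} proves it in the whole of Gabai's range.

\section{Preliminaries}

We collect the facts that we need about projections, laminations and the mapping class group. Set $n=\xi-1$.

A \emph{domain} is an isotopy class of connected essential subsurface $Y\subseteq S$ other than a pair of pants. Annuli are allowed, and ``subsurface'' in the introduction means domain. See \cite{MM2} for the graph $\C(Y)$ and the projection $\pi_Y$. The projection is defined on markings, on curves that cut $Y$, and, when $Y$ is proper, on ending laminations. Its values are sets of uniformly bounded diameter; we choose a vertex in each, and write $d_Y(a,b)$ for the distance from $\pi_Y(a)$ to $\pi_Y(b)$. We abbreviate $d_S$ to $d$. A curve that does not cut $Y$ is within distance $1$ of each component of $\partial Y$.

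The graphs $\C(Y)$ are uniformly hyperbolic. We write $(a|b)_w$ for the Gromov product, extended to $\C(Y)\cup\partial\C(Y)$. Fix $\delta$ so large that Gromov products pass to limits with error at most $\delta$, that
\begin{equation}\label{four}
(a|b)_w\ge\min\{(a|e)_w,(e|b)_w\}-\delta,
\end{equation}
and that, whenever $y$ lies on a geodesic between vertices $a$ and $a'$,
\begin{equation}\label{convex}
\min\{(a|b)_w,(a'|b)_w\}-\delta\le (y|b)_w\le\max\{(a|b)_w,(a'|b)_w\}+\delta .
\end{equation}
Hulls are uniformly quasiconvex. Thus if $Q'$ lies in the $r$-neighborhood of $\hull(Q)$, then $\hull(Q')$ lies in a neighborhood of $\hull(Q)$ whose size depends only on $r$. For a fixed small $\varepsilon>0$, we take visual metrics on $\partial\C$ satisfying
\[ \tfrac12e^{-\varepsilon(\lambda|\lambda')_o}\le\rho_o(\lambda,\lambda')\le e^{-\varepsilon(\lambda|\lambda')_o}. \]
Another choice would affect only the constant in Theorem \ref{discs}.

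A map $\gamma\colon[a,b]\to\C(Y)$ is an \emph{unparametrized $D$-quasigeodesic} if there are $a=t_0\le\dots\le t_N=b$ such that each $\gamma([t_i,t_{i+1}])$ has diameter at most $D$, and $\gamma(t_i)$ and $\gamma(t_j)$ are at distance at least $|i-j|/D-D$. Up to a controlled change in $D$, this property survives restriction, bounded perturbation, and the addition of a piece of bounded diameter at each end.

We use two theorems about $\C$, due to Masur and Minsky \cite{MM2} and to Bowditch \cite{Bo} respectively.

\begin{theorem}[Bounded geodesic image theorem]\label{BGI}
There is a constant $M$ such that if $Y$ is a proper domain and $d_Y(\alpha,\beta)>M$, then every geodesic from $\alpha$ to $\beta$ has a vertex that does not cut $Y$.
\end{theorem}

\begin{theorem}[Acylindricity]\label{acyl}
For every $r$ there is an $\ell$ such that, if $d(\alpha,\beta)\ge\ell$, then only finitely many mapping classes move both $\alpha$ and $\beta$ by at most $r$.
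\end{theorem}

The space $\PML$ of projective measured laminations on $S$ is a PL sphere of dimension $2n+1$. For an ending lamination $\lambda$, let $\Sigma_\lambda\subset\PML$ be the set of measures supported on $\lambda$. It is a compact convex subset of a train track polyhedron. Its dimension is at most $n$, because the cone over it is isotropic for Thurston's symplectic form \cite{Pa,PH}. The measures supported in a given pants decomposition form a PL $n$-simplex.

Klarreich's theorem \cite{Kl} says that a sequence of curves converges to $\lambda\in\partial\C$ if and only if all of its accumulation points in $\PML$ lie in $\Sigma_\lambda$. The same holds in every non-annular domain, the case of the Farey graph being classical. We record a standard consequence.

\begin{lemma}\label{sub}
Suppose that $\nu\in\PML$ is not a weighted multicurve. Then there are a non-annular domain $Y$, possibly $S$, and a point $a\in\partial\C(Y)$ with the following property: if curves $\alpha_i$ converge to $\nu$ in $\PML$, then they eventually cut $Y$, and $\pi_Y(\alpha_i)\to a$.
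\end{lemma}

\begin{proof}
Let $a$ be a minimal component of the support of $\nu$ that is not a closed curve, and let $Y$ be the domain that it fills. Realize everything geodesically in a hyperbolic metric. Every Hausdorff limit of the $\alpha_i$ contains $a$. So for large $i$ there are components $\alpha_i'$ of $\alpha_i\cap Y$ which follow longer and longer leaf segments of $a$, more and more closely. Let $\beta_i$ be a curve in $Y$ that is disjoint from or equal to $\alpha_i'$. It is uniformly close to $\pi_Y(\alpha_i)$. Since $a$ is minimal, no accumulation point of the $\beta_i$ in $\PML(Y)$ can cross $a$. Since $a$ fills $Y$, every accumulation point is supported on $a$. Now apply Klarreich's theorem in $Y$.
\end{proof}

Our topological input is the following. The last part is the main proposition of \cite[\S2]{G2}, with continuity written in terms of sequences.

\begin{theorem}[Gabai \cite{G1,G2}]\label{gabai}
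\leavevmode
\begin{enumerate}
\item $\partial\C$ is path connected and locally path connected.
\item $\partial\C$ is $(n-1)$-connected.
\item If $k\le 2n$ and $f\colon\Sph^k\to\partial\C$ is continuous, then there is a continuous map $\Delta\colon\Ball^{k+1}\setminus\Sph^k\to\PML$ such that, whenever $z_i\to z\in\Sph^k$, all accumulation points of $\Delta(z_i)$ lie in $\Sigma_{f(z)}$.
\end{enumerate}
\end{theorem}

Finally, we fix a model for the mapping class group. Let $\Gamma$ be a torsion-free subgroup of finite index. It acts freely and cocompactly on a contractible, locally finite simplicial complex $X$; see \cite{Iv}. Give $X$ the path metric $d_X$ in which simplices are regular with unit edges, and write $B(x,r)$ for closed balls. By cocompactness $X$ is \emph{uniformly contractible}: each $B(x,r)$ contracts inside $B(x,r')$, where $r'$ depends only on $r$. By simplicial approximation, a map of an $m$-dimensional complex into $X$ can be homotoped into the skeleton $X^{(m)}$ in such a way that each point moves within one simplex.

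Assign a marking to each open simplex, equivariantly, and let $\pi_Y(x)$ be the projection of the marking assigned to $x\in X$. We choose $\pi=\pi_S$ to be equivariant, with $\pi(x)$ a base curve of this marking. In distances and Gromov products taken in $\C$, we write $x$ in place of $\pi(x)$. Fix a vertex $x_0\in X$ and put $c=\pi(x_0)$. The orbit $\Gamma c$ is coarsely dense in $\C$. It is also dense in $\PML$, since it accumulates on the attracting lamination of every pseudo-Anosov map.

There is a constant $A\ge1$ for which the following hold, for all domains $Y$.
\begin{enumerate}
\item[(P1)] If $d_X(x,x')\le1$, then $d_Y(x,x')\le A$. If $\pi(x)$ cuts $Y$, then $d_Y(x,\pi(x))\le A$.
\item[(P2)] If $Y$ is proper, then each $\lambda\in\partial\C$ has a neighborhood in $\C\cup\partial\C$ in which all curves and laminations cut $Y$ and project within $A$ of $\pi_Y(\lambda)$.
\item[(P3)] A subset of $X$ on which $\sup_Y d_Y(x_0,\cdot)$ is bounded is itself bounded.
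\item[(P4)] Any two vertices of $X$ are joined by a \emph{hierarchy path}: an edge path which is an $(A,A)$-quasigeodesic and which projects to an unparametrized $A$-quasigeodesic in every domain.
\item[(P5)] For every finite non-empty $V\subset X$ there is an $(A,A)$-coarsely Lipschitz map $q\colon X\to X$, fixing $V$ pointwise, such that every $\pi_Y q(X)$ lies in the $A$-neighborhood of $\hull(\pi_Y V)$.
\end{enumerate}
Here (P1), (P3) and (P4) are from \cite{MM2}; see also \cite[\S4]{BHS}. Property (P2) follows from Theorem \ref{BGI}, since any Hausdorff limit of curves converging to $\lambda$ contains $\lambda$. Property (P5) is the retraction onto hulls of Behrstock, Hagen and Sisto \cite[Proposition 6.3]{BHS}; its constants do not depend on the size of $V$.

\section{Ascending maps}\label{ascending}

Both theorems are proved by building a path or disc in $X$ and then pushing it to infinity. The push is obtained by iterating one map, which moves points a bounded distance in $X$ and makes definite progress in $\C$. In this section we reduce the existence of such a map to a filling property.

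The reduction follows a known pattern. Bieri and Geoghegan \cite{BG} use compactness in a similar way to build maps that shift Busemann functions, for actions on proper CAT(0) spaces. For hyperbolic groups, the link between local connectivity of the boundary and the complements of its points goes back to Bestvina and Mess \cite{BM}; see also \cite{Ba,HR}.

We first interpolate in $X$ without leaving hulls.

\begin{lemma}\label{hulls}
There is a constant $E$ with the following property. Let $Z$ be a simplicial complex of dimension at most $n$, and let $Z_0$ be a subcomplex containing all of its vertices. Then every continuous $u\colon Z_0\to X$ extends continuously over $Z$ so that, for every simplex $\sigma$ and every domain $Y$, the set $\pi_Y u(\sigma)$ lies in the $E$-neighborhood of $\hull(\pi_Y u(\sigma\cap Z_0))$.
\end{lemma}

\begin{proof}
Consider first a map $u$ of a sphere into $X$. Let $X'$ be the smallest subcomplex containing its image, and apply (P5) to the vertex set of $X'$. Define $\bar q\colon X\to X$ to be the identity on $X'$ and to agree with $q$ on $X^{(0)}$. Extend it over the other simplices by induction on dimension, using uniform contractibility. Then $\bar q$ is continuous and is at uniformly bounded distance from $q$. Composing any filling of $u$ with $\bar q$ gives a filling of $u$ whose projection to each $Y$ is uniformly close to the hull of the projection of $u$.

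Now fill in the simplices of $Z$ in this way, one dimension at a time. There are at most $n$ stages, so the lemma follows from the quasiconvexity of hulls.
\end{proof}

A \emph{height function} is a pointwise limit of functions $d(o,\cdot)+N$ on the vertices of $\C$, where $o$ is a vertex and $N\in\mathbb Z$. Height functions are integer valued and $1$-Lipschitz. They are preserved by pointwise limits, by adding integers, and by composition with elements of $\Gamma$. A basic neighborhood of $h$ consists of the height functions that agree with $h$ on a given finite set. Although $\C$ is not locally finite, any closed set of height functions on which $h(c)$ is bounded is compact and metrizable. For $x\in X$ we write $h(x)=h(\pi(x))$, and $\{h\ge t\}$ always denotes a subset of $X$.

Put
\[ (h|a)_w=\tfrac12\big(h(w)+d(w,a)-h(a)\big). \]
This is $1$-Lipschitz in $w$, is at most $d(w,a)$, and equals $(o|a)_w$ when $h=d(o,\cdot)+N$. Hence \eqref{four} remains true when one of the three points is replaced by $h$ and the other two are vertices. In particular, if $(h|a)_w\ge\ell$ for an integer $\ell\ge0$, then the vertex $y$ at distance $\ell$ from $w$ on a geodesic from $w$ to $a$ satisfies
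\begin{equation}\label{descend}
(h|y)_w\ge\ell-\delta,\qquad\text{that is,}\qquad h(y)\le h(w)-\ell+2\delta .
\end{equation}

Suppose that $(h|\cdot)_c$ is unbounded. By \eqref{four}, there is then a unique $\eta\in\partial\C$ such that vertices $a_i$ converge to $\eta$ if and only if $(h|a_i)_c\to\infty$, and moreover
\begin{equation}\label{pole}
(h|a)_c\le(a|\eta)_c+2\delta
\end{equation}
for every vertex $a$. We call $\eta$ the \emph{pole} of $h$. If $(h|\cdot)_c$ is bounded, then $h$ has no pole, and any requirement to miss the pole is vacuous.

\begin{lemma}\label{high}
Let $Q\subset\partial\C$ be a compact set that misses the pole of $h$. For every $t$ there is a $T$ such that $h(a)\ge t$ whenever $(a|\lambda)_c\ge T$ for some $\lambda\in Q$.
\end{lemma}

\begin{proof}
Otherwise there are vertices $a_i$ with $h(a_i)<t$ that converge to a point of $Q$. Then $d(c,a_i)\to\infty$, so $(h|a_i)_c\to\infty$, and the limit is the pole.
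\end{proof}

An \emph{ascending map} for $h$, with constant $R$, is a continuous map $\psi\colon X^{(m)}\to X^{(m)}$ such that
\[ d_X(x,\psi(x))\le R\quad\text{and}\quad h(\psi(x))\ge h(x)+1\qquad\text{for all }x\in X^{(m)}. \]
We will prove the following statement by induction, for $0\le m\le n$:
\begin{enumerate}
\item[$(\mathrm A_m)$] \emph{There is an $R$ such that every height function has an ascending map on $X^{(m)}$ with constant $R$.}
\end{enumerate}
The next lemma shows what it is good for.

\begin{lemma}\label{limit}
For every $R$ there is a $K$ with the following property. Let $\psi$ be an ascending map for $h$ on $X^{(m)}$, with constant $R$. Then $\Phi(x)=\lim_j\pi(\psi^j(x))$ defines a continuous map $\Phi\colon X^{(m)}\to\partial\C$ which misses the pole of $h$, and:
\begin{enumerate}
\item $(\psi^j(x)\,|\,\Phi(x))_x\ge j-K$ for all $j\ge0$;
\item $d_Y(x,\Phi(x))\le K$ for every proper domain $Y$;
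\item if $h=d(o,\cdot)$, then $(x\,|\,\Phi(x))_o\ge d(o,x)-K$. In this case, $\pi(x_i)\to\lambda\in\partial\C$ implies $\Phi(x_i)\to\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y_j=\pi(\psi^j(x))$. Since $h$ is $1$-Lipschitz, (P1) gives
\[ |i-j|\le d(y_i,y_j)\le (AR+A)|i-j|. \]
So there is $\kappa=\kappa(R)$ such that $\{y_i,\dots,y_j\}$ is within Hausdorff distance $\kappa$ of any geodesic from $y_i$ to $y_j$. This gives the convergence and (1). For fixed $j$, if $x'$ is close enough to $x$, then both $d_X(x,x')$ and $d_X(\psi^j(x),\psi^j(x'))$ are at most $1$. By (1), $(\Phi(x)|\Phi(x'))_x$ is then at least $j$ minus a constant. Hence $\Phi$ is continuous.

Along a geodesic from $y_0$ to $y_j$ we have $h\ge h(y_0)-\kappa$. By \eqref{descend}, it follows that $(h|y_j)_{y_0}\le\kappa+2\delta+1$. So $\Phi(x)$ is not the pole. The same bound gives (3), because $(o|y_j)_{y_0}+(y_0|y_j)_o=d(o,y_0)$.

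For (2), let $\beta$ be a component of $\partial Y$. The indices $i$ with $d(y_i,\beta)\le\kappa+1$ span an interval $I$, possibly empty, of length at most $2\kappa+2$. If $[i,j]$ is disjoint from $I$, then every vertex of a geodesic from $y_i$ to $y_j$ cuts $Y$. Theorem \ref{BGI} and (P1) then give $d_Y(\psi^i(x),\psi^j(x))\le M+2A$. Crossing $I$ takes at most $2\kappa+4$ steps, each of which moves the projection by at most $AR+A$. Thus $d_Y(x,\psi^j(x))$ is bounded in terms of $R$ alone. Letting $j\to\infty$ and using (P2) proves (2).
\end{proof}

By (2) and (P1), every lamination $\Phi(x)$ is cobounded.

Say that $h$ has \emph{$m$-lag $\Lambda$} if, for all $0\le k\le m$ and all $t$, every continuous map $\Sph^k\to\{h\ge t\}$ extends to a continuous map $\Ball^{k+1}\to\{h\ge t-\Lambda\}$. Fillings of this kind can be obtained from fillings at infinity. Rafi and Schleimer \cite{RS} argue similarly to connect shells in $\C$.

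\begin{lemma}\label{push}
Assume $(\mathrm A_m)$, where $m\le n-1$. Then there is a constant $\Lambda_0$ with the following property. Given a height function $h$ and a map $u\colon\Sph^k\to\{h\ge t\}$ with $k\le m$, there is a continuous $f\colon\Sph^k\to\partial\C$, missing the pole of $h$, such that:
\begin{enumerate}
\item for every $T$, the map $u$ is homotopic in $\{h\ge t-\Lambda_0\}$ to a map $u'$ with $(u'(z)|f(z))_c\ge T$ for all $z$;
\item if $f$ bounds a disc in $\partial\C$ that misses the pole, then $u$ bounds a disc in $\{h\ge t-\Lambda_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At the cost of lowering $h$ by at most $A$, homotope $u$ into $X^{(m)}$. Let $\psi$ be the ascending map for $h$, and put $f=\Phi\circ u$. By uniform contractibility, $\psi$ is homotopic to the inclusion $X^{(m)}\to X$ by a homotopy whose tracks have diameter bounded in terms of $R$. So all of the maps $\psi^j\circ u$ are homotopic to $u$ in $\{h\ge t-\Lambda_0\}$, for a constant $\Lambda_0\ge0$ depending only on $R$. Lemma \ref{limit}(1) shows that $u'=\psi^j\circ u$ satisfies (1) when $j$ is large.

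For (2), let $F$ be such a disc. Take $T$ from Lemma \ref{high} for the set $F(\Ball^{k+1})$ and the level $t$, and put $T'=T+E+2\delta$. Triangulate $\Ball^{k+1}$ so finely that $(F(z)|F(z'))_c\ge T'$ whenever $z$ and $z'$ lie in one simplex. Take $u'$ as in (1) for the constant $T'$. For each interior vertex $v$, choose $u'(v)\in X$ with $(u'(v)|F(v))_c\ge T'$. Extend $u'$ over the ball by Lemma \ref{hulls}. By \eqref{four} and \eqref{convex}, we have $(u'(z)|F(z))_c\ge T$ for every $z\in\Ball^{k+1}$. So the extension lies in $\{h\ge t\}$.
\end{proof}

So far the size of a filling in $X$ is not controlled. Compactness of the space of height functions supplies the control.

\begin{lemma}\label{bounded}
Let $\mathcal K$ be a compact set of height functions, each with $m$-lag $\Lambda$, and put $\Lambda'=(m+1)\Lambda+A$. For every $r$ there is $\theta(r)\ge r$ such that, for all $h\in\mathcal K$, $k\le m$ and $t$, every map
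\[ \Sph^k\to B(x_0,r)\cap\{h\ge t\} \]
bounds a disc in $B(x_0,\theta(r))\cap\{h\ge t-\Lambda'\}$.
\end{lemma}

\begin{proof}
Let $X'$ be a finite subcomplex containing $B(x_0,r)$, and fix $h\in\mathcal K$. It suffices to consider the finitely many values $t$ that $h$ takes on $X'$. Let $X'_t$ be the union of those closed simplices of $X'$ on whose interiors $h\ge t$. Then $h\ge t-A$ on $X'_t$. Each sphere in the statement lies in $X'_t$, and is homotopic there into the $m$-skeleton $Z_t$ of $X'_t$.

Extend the inclusion of $Z_t$ over the cone on $Z_t$, sending the cone point into $Z_t$ and filling cells in order of dimension. This takes $m+1$ stages, so it can be done in $\{h\ge t-\Lambda'\}$. The complex $X'$ and these finitely many cones lie in some ball $B(x_0,r_h)$. This proves the lemma for $h$ alone, with $\theta(r)=r_h$.

The same complexes and cones work for every height function that agrees with $h$ on the finite set $\pi(B(x_0,r_h))$. These functions form a neighborhood of $h$, and finitely many such neighborhoods cover $\mathcal K$.
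\end{proof}

\begin{lemma}\label{step}
The statement $(\mathrm A_0)$ holds. If there is a $\Lambda$ such that every height function has $m$-lag $\Lambda$, then $(\mathrm A_{m+1})$ holds.
\end{lemma}

\begin{proof}
Applying Lemma \ref{high} to a single point shows that every height function is unbounded above on $X^{(0)}$. So for a fixed vertex $x$, the open sets $\{h: h(x')\ge1\}$ with $x'\in X^{(0)}$ cover the compact set $\{h:h(x)=0\}$. Take a finite subcover. As $\Gamma$ has finitely many orbits of vertices, this gives $(\mathrm A_0)$.

For the second claim, apply Lemma \ref{bounded} to $\{h:h(c)=0\}$, and translate by $\Gamma$. We find that for every height function $h$ and every $k\le m$, a $k$-sphere of diameter at most $r$ in $\{h\ge t\}$ bounds a disc in $\{h\ge t-\Lambda'\}$ whose diameter is bounded in terms of $r$ alone.

Fix an integer $L\ge(m+1)\Lambda'+2A+1$. Given $h$, define $\psi$ on $X^{(0)}$ to be the $L$th iterate of the map provided by $(\mathrm A_0)$. Extend $\psi$ over $X^{(m+1)}$ one dimension at a time, using the discs just described. At each stage the displacement of $\psi$ remains bounded independently of $h$. If $x$ lies in an $i$-simplex $\sigma$, then
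\[ h(\psi(x))\ \ge\ \min_{v\in\sigma^{(0)}}h(v)+L-i\Lambda'\ \ge\ h(x)+A+1 . \]
Finally, move the image of $\psi$ into $X^{(m+1)}$ by simplicial approximation. This lowers $h$ by at most $A$.
\end{proof}

\section{Warm-up: paths}

Before treating discs we prove Theorem \ref{paths}, which needs only $(\mathrm A_1)$. In this dimension poles cause little trouble, because $\partial\C$ has no cut points. That fact is known; see \cite[\S1]{G2}, or apply \cite{Wr} with a moving basepoint. We include a short proof by Dehn twisting. It uses a large twist to force geodesics near a prescribed curve, as in \cite{AT}.

\begin{lemma}\label{cut}
For every $\eta\in\partial\C$, the space $\partial\C\setminus\{\eta\}$ is path connected.
\end{lemma}

\begin{proof}
Choose curves $\alpha_1,\dots,\alpha_s$ which span a connected subgraph of $\C$, and whose Dehn twists $\tau_1,\dots,\tau_s$ generate the pure mapping class group $G$. Fix $\lambda_0\in\partial\C$, and a compact path connected set $Q\subset\partial\C$ containing $\lambda_0$ and every $\tau_i\lambda_0$. By (P2), the projection of $Q$ to any given annulus is bounded.

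Let $\phi\in G$, and suppose that $\alpha_i$ and $\alpha_j$ are adjacent. Up to bounded error, $\tau_i^N\tau_j^{N'}$ moves projections to the annuli about $\alpha_i$ and $\alpha_j$ by $|N|$ and $|N'|$ respectively. So $\phi\tau_i^N\tau_j^{N'}Q$ misses $\eta$ whenever $(N,N')$ lies outside a large square in $\mathbb Z^2$. The complement of this square is connected. Hence the corresponding points $\phi\tau_i^N\tau_j^{N'}\lambda_0$ all lie in one path component of $\partial\C\setminus\{\eta\}$.

Let $W(\phi,i)$ be the path component that contains $\phi\tau_i^N\lambda_0$ for large $N$. We have shown that it is well defined and independent of $i$. Clearly $W(\phi\tau_i^{\pm1},i)=W(\phi,i)$, so it is also independent of $\phi$. Call it $W$.

Given $\lambda\in\partial\C$, choose $\phi$ so that $\alpha=\phi\alpha_1$ is close to $\lambda$. For large $N$, the projections of $c$ and of $\lambda'=\phi\tau_1^N\lambda_0$ to the annulus about $\alpha$ are far apart. By (P2) and Theorem \ref{BGI}, geodesics from $c$ to curves near $\lambda'$ pass within distance $1$ of $\alpha$. So $(\alpha|\lambda')_c\ge d(c,\alpha)-1-\delta$, and $\lambda'\in W$ is also close to $\lambda$. Thus $W$ is dense. The path components of $\partial\C\setminus\{\eta\}$ are open by Theorem \ref{gabai}(1), so $W$ is the only one.
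\end{proof}

Since $(\mathrm A_0)$ holds, Lemmas \ref{push} and \ref{cut} show that every height function has $0$-lag $\Lambda_0$. By Lemma \ref{step}, $(\mathrm A_1)$ holds. It remains to find a path in $X$ to push.

\begin{lemma}\label{line}
There is a constant $D_0$ with the following property. For any distinct $\lambda^-,\lambda^+\in\partial\C$ there is an edge path $u\colon\mathbb R\to X^{(1)}$ with $\pi(u(s))\to\lambda^\pm$ as $s\to\pm\infty$. For every proper domain $Y$, the map $\pi_Y\circ u$, extended by the values $\pi_Y(\lambda^\pm)$ at $\pm\infty$, is an unparametrized $D_0$-quasigeodesic.
\end{lemma}

\begin{proof}
Choose vertices $x_i^\pm$ with $\pi(x_i^\pm)\to\lambda^\pm$, and let $u_i$ be a hierarchy path from $x_i^-$ to $x_i^+$. We claim that for each $r$, the points $x\in\bigcup_i u_i$ with $d(c,x)\le r$ form a bounded subset of $X$.

By (P3), it suffices to bound $d_Y(x_0,x)$ independently of $x$ and of the proper domain $Y$. If some component of $\partial Y$ is farther than $r+1$ from $c$, then Theorem \ref{BGI} gives $d_Y(x_0,x)\le M+2A$. Otherwise, all curves that do not cut $Y$ lie within $r+2$ of $c$. There is an $i_0$, depending on $r$ but not on $Y$, such that for $i\ge i_0$ the geodesics from $\pi(x_{i_0}^\pm)$ to $\pi(x_i^\pm)$ avoid this ball. By Theorem \ref{BGI} and (P1), the distances $d_Y(x_0,x_i^\pm)$ are therefore bounded independently of $i$ and $Y$. If $x\in u_i$, then $\pi_Y(x)$ is uniformly close to a geodesic from $\pi_Y(x_i^-)$ to $\pi_Y(x_i^+)$. The claim follows.

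The products $(x_i^-|x_i^+)_c$ are bounded, so by the claim all of the $u_i$ meet one finite set of vertices. Parametrize them so that $u_i(0)$ lies in this set. Since $X$ is locally finite, a subsequence converges to an edge path $u\colon\mathbb R\to X^{(1)}$. This path is a quasigeodesic, so the claim gives $d(c,u(s))\to\infty$ as $|s|\to\infty$. For $s>0$ and large $i$, the curve $\pi(u(s))$ is uniformly close to a geodesic from $\pi(u(0))$ to $\pi(x_i^+)$. Hence $\pi(u(s))\to\lambda^+$ as $s\to+\infty$, and similarly at $-\infty$.

Each compact subpath of $u$ lies on a hierarchy path. By (P1) and (P2), we have $d_Y(u(s),\lambda^\pm)\le2A$ when $\pm s$ is large. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{paths}]
Let $\Phi\colon X^{(1)}\to\partial\C$ be the map given by $(\mathrm A_1)$ and Lemma \ref{limit} for $h=d(c,\cdot)$. Given $\lambda^-\neq\lambda^+$, take $u$ from Lemma \ref{line} and define
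\[ \gamma(s)=\Phi(u(s))\quad\text{for }s\in\mathbb R,\qquad \gamma(\pm\infty)=\lambda^\pm . \]
By Lemma \ref{limit}(3), $\gamma$ is continuous on $[-\infty,\infty]$. By Lemma \ref{limit}(2), its interior points are cobounded, and $\pi_Y\circ\gamma$ stays within $K$ of $\pi_Y\circ u$ for every proper $Y$. So $\pi_Y\circ\gamma$ is an unparametrized quasigeodesic whose constant depends only on $D_0$ and $K$.
\end{proof}

\section{Discs at infinity}

In higher dimensions, Theorem \ref{gabai} provides discs in $\partial\C$ but does not say that they can avoid a given point. Lemma \ref{push} therefore applies directly only to height functions without a pole. We reduce the general case to this one in two steps. First, far out in $X$ but over a bounded part of $\C$, every height function looks like one without a pole. Second, a sphere can be filled so that all of its low points lie in such a region.

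\begin{lemma}\label{escape}
Let $h$ be a height function, and let $\phi_i\in\Gamma$ be distinct elements such that $d(c,\phi_ic)$ is bounded. If $h\circ\phi_i$ converges to $h'$, then $h'$ has no pole.
\end{lemma}

\begin{proof}
Say $d(c,\phi_ic)\le b$, and take an integer $\ell$ from Theorem \ref{acyl} for $r=4b+4\delta$. If $h'$ has a pole, then by \eqref{descend} there is a vertex $y$ with $d(c,y)=\ell$ and $(h'|y)_c\ge\ell-\delta$. For large $i$ we have $(h|\phi_iy)_{\phi_ic}=(h'|y)_c$, and so $(h|\phi_iy)_c\ge\ell-\delta-b$. By \eqref{four}, for large $i$ and $j$,
\[ d(\phi_iy,\phi_jy)\le 2(\ell+b)-2(\ell-2\delta-b)=r . \]
Fixing $j$, we obtain infinitely many elements $\phi_j^{-1}\phi_i$ that move both $c$ and $y$ by at most $r$. This is a contradiction.
\end{proof}

The second step rests on a dimension count that we take from Gabai \cite{G2}: a generic $n$-disc in $\PML$ contains no weighted multicurve.

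\begin{lemma}\label{far}
Assume $(\mathrm A_m)$, where $m\le n-1$. Let $h$ have pole $\eta$, and let $u\colon\Sph^k\to\{h\ge t\}$ with $k\le m$. Then $u$ is homotopic in $\{h\ge t-\Lambda_0\}$ to a map $u'\colon\Sph^k\to\{h\ge t\}$ for which there is a number $b$ with the following property. For every $r$, the map $u'$ has an extension $U\colon\Ball^{k+1}\to X$ such that each point $x$ of the image with $h(x)<t$ satisfies
\[ d(c,x)\le b\qquad\text{and}\qquad d_X(x_0,x)>r . \]
\end{lemma}

\begin{proof}
Take $f$ from Lemma \ref{push}, and $\Delta$ from Theorem \ref{gabai}(3). The set $\Sigma_\eta$ and the weighted multicurves lie in countably many compact polyhedra of dimension at most $n$, and
\[ (k+1)+n<2n+1=\dim\PML . \]
By general position and the Baire category theorem, we may perturb $\Delta$ so that it misses all of them. We make the size of the perturbation tend to zero at $\Sph^k$, so that the boundary behavior of $\Delta$ is preserved.

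We begin with the choices that do not depend on $r$. Take $T$ from Lemma \ref{high} for the set $f(\Sph^k)$ and the level $t$, and put $T'=T+E+\delta$. Take $u'$ from Lemma \ref{push}(1) with $(u'(z)|f(z))_c\ge T'+\delta$ for all $z$. In particular $h\circ u'\ge t$.

Let $z\in\Sph^k$. By Klarreich's theorem, there is an open set $O_z\supset\Sigma_{f(z)}$ in $\PML$ such that every curve $\alpha\in O_z$ has $(\alpha|f(z))_c\ge T'$. Choose an open neighborhood $V_z$ of $z$ in $\Ball^{k+1}$ such that
\[ \Delta(V_z\setminus\Sph^k)\subset O_z,\qquad (u'(z')|f(z))_c\ge T'\ \text{ for all } z'\in V_z\cap\Sph^k . \]
Select finitely many of the $V_z$ that cover $\Sph^k$, and call them \emph{outer sets}. The complement $P$ of their union is a compact subset of the open ball. Let $O$ be an open neighborhood of $\Delta(P)$ whose closure misses $\Sigma_\eta$. By Klarreich's theorem again, there is a $b_0$ such that $(\alpha|\eta)_c\le b_0$ for all curves $\alpha\in O$.

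Now let $r$ be given. For $z\in P$, apply Lemma \ref{sub} to $\Delta(z)$, obtaining a domain $Y_z$ and a point $a_z\in\partial\C(Y_z)$. By that lemma and (P1), $\Delta(z)$ has an open neighborhood $O_z\subset O$ such that
\begin{equation}\label{deep}
\big(\pi_{Y_z}(x)\,\big|\,a_z\big)_{\pi_{Y_z}(x_0)}>Ar+A+E+\delta\qquad\text{whenever }\pi(x)\in O_z .
\end{equation}
Put $V_z=\Delta^{-1}(O_z)$. Select finitely many of these sets that cover $P$, and call them \emph{inner sets}.

Triangulate $\Ball^{k+1}$ so that each simplex lies in an outer or an inner set. Let $v$ be an interior vertex. The intersection of the $O_z$, over the selected sets $V_z$ that contain $v$, is an open neighborhood of $\Delta(v)$. It therefore contains $\phi c$ for some $\phi\in\Gamma$, and we set $U(v)=\phi x_0$. Set $U=u'$ on $\Sph^k$, and extend $U$ over the ball by Lemma \ref{hulls}.

Let $\sigma$ be a simplex and let $x\in U(\sigma)$. If $\sigma$ lies in an outer set $V_z$, then \eqref{convex} gives $(x|f(z))_c\ge T$, so $h(x)\ge t$. Suppose instead that $\sigma$ lies in an inner set $V_z$. Then $\sigma$ misses $\Sph^k$, and $\pi\circ U$ sends its vertices into $O_z$. By \eqref{convex} and \eqref{deep}, we have $d_{Y_z}(x_0,x)>Ar+A$, and so $d_X(x_0,x)>r$ by (P1). Also \eqref{convex} gives $(x|\eta)_c\le b_0+E+\delta$. If $h(x)<t$, then by \eqref{pole},
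\[ d(c,x)=2(h|x)_c+h(x)-h(c)\le 2(b_0+E+3\delta)+t-h(c). \]
The right side does not depend on $r$, and we take it as $b$.
\end{proof}

We can now complete the induction. Theorem \ref{discs} will follow by pushing a suitable disc in $X$ to infinity.

\begin{theorem}\label{main}
The statement $(\mathrm A_m)$ holds for all $0\le m\le n$.
\end{theorem}

\begin{proof}
Assume $(\mathrm A_m)$ for some $m\le n-1$. By Lemma \ref{step}, it suffices to find one $m$-lag that works for all height functions. By Lemma \ref{push}(2) and Theorem \ref{gabai}(2), every height function without a pole has $m$-lag $\Lambda_0$. Put
\[ \Lambda'=(m+1)\Lambda_0+A,\qquad \Lambda=(m+1)\Lambda'+A . \]
We show that a height function $h$ with a pole has $m$-lag $\Lambda$. Let $u\colon\Sph^k\to\{h\ge t\}$ with $k\le m$, and take $u'$ and $b$ from Lemma \ref{far}. It is enough to fill $u'$ in $\{h\ge t-\Lambda\}$.

Choose $r_0$ so that the translates of $B(x_0,r_0)$ cover $X$, and let
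\[ \mathcal G=\{\phi\in\Gamma:\ d(c,\phi c)\le b+Ar_0+A\}. \]
Let $\mathcal K$ be the set of limits of $h\circ\phi_i$, over all sequences of distinct elements $\phi_i\in\mathcal G$. It is compact, and by Lemma \ref{escape} its members have no pole. Let $\theta$ be the function that Lemma \ref{bounded} provides for $\mathcal K$ and the lag $\Lambda_0$.

A point $x$ with $d(c,x)\le b$ has $h(x)\ge h(c)-b$. Iterating an ascending map from a nearby vertex, we find $s_0\ge1$ such that every such $x$ is within $s_0$ of a point of $\{h\ge t\}$. Define
\[ s_{i+1}=\theta(s_i+r_0+1)+r_0+1 . \]
By compactness, for all but finitely many $\phi\in\mathcal G$ the function $h\circ\phi$ agrees on $B(x_0,s_{m+1})$ with a member of $\mathcal K$. Choose $r$ so that $B(x_0,r)$ contains $B(\phi x_0,r_0)$ for each of the exceptions $\phi$. Let $U$ be the extension of $u'$ that Lemma \ref{far} provides for this $r$.

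Triangulate $\Ball^{k+1}$ so that the image of each simplex under $U$ has diameter at most $1$. Call a vertex $v$ \emph{low} if $h(U(v))<t$. No vertex of $\Sph^k$ is low. For each low vertex $v$, choose $\phi_v\in\Gamma$ with $U(v)\in B(\phi_vx_0,r_0)$. By Lemma \ref{far}, the element $\phi_v$ lies in $\mathcal G$ and is not one of the exceptions.

We construct a map $U'$ that agrees with $U$ on all simplices without low vertices, and such that for every $i$-simplex $\sigma$ and every vertex $v$ of $\sigma$,
\begin{equation}\label{induct}
U'(\sigma)\subset B(U(v),s_i)\cap\{h\ge t-A-i\Lambda'\}.
\end{equation}
Simplices without low vertices satisfy this already. For a low vertex $v$, let $U'(v)$ be a point of $B(U(v),s_0)\cap\{h\ge t\}$.

Suppose that $U'$ is defined on the $i$-skeleton, and let $\sigma$ be an $(i+1)$-simplex with a low vertex $v$. By \eqref{induct}, the sphere $\phi_v^{-1}U'(\partial\sigma)$ lies in $B(x_0,s_i+r_0+1)$. Apply Lemma \ref{bounded} to a member of $\mathcal K$ that agrees with $h\circ\phi_v$ on $B(x_0,s_{m+1})$, and translate the resulting disc by $\phi_v$. This extends $U'$ over $\sigma$, with image in
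\[ B\big(\phi_vx_0,\theta(s_i+r_0+1)\big)\cap\{h\ge t-A-(i+1)\Lambda'\}, \]
so \eqref{induct} holds for $\sigma$. After $k+1\le m+1$ stages, $U'$ fills $u'$ in $\{h\ge t-\Lambda\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discs}]
Let $\Phi\colon X^{(n)}\to\partial\C$ be the map given by $(\mathrm A_n)$ and Lemma \ref{limit} for $h=d(o,\cdot)$. Its constant $K$ does not depend on $o$. Put
\[ T=\inf_{z,z'\in\Sph^k}(f(z)|f(z'))_o , \]
so that $\diam_of(\Sph^k)\ge\frac12e^{-\varepsilon T}$.

Take a locally finite triangulation of the open ball whose simplices shrink to points as they approach $\Sph^k$. For each vertex $v$, let $z_v$ be a nearest point of $\Sph^k$. Since $f$ is not constant, Lemma \ref{line} gives a path in $X$ running from some other point of $f(\Sph^k)$ to $f(z_v)$. Choose $u(v)$ so far along this path that
\[ (u(v)\,|\,f(z_v))_o\ge T+\frac1{1-|v|}. \]
For every proper domain $Y$, the point $\pi_Y(u(v))$ is uniformly close to $\hull(\pi_Yf(\Sph^k))$. Extend $u$ over the open ball by Lemma \ref{hulls}, and move it into $X^{(n)}$ by simplicial approximation. This is possible because $k+1\le n$, and the conclusion of Lemma \ref{hulls} persists with $E+A$ in place of $E$. Define $F=\Phi\circ u$ on the open ball and $F=f$ on $\Sph^k$.

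Suppose that interior points $z_i$ converge to $z\in\Sph^k$. The vertices $v$ of the simplices containing $z_i$ also converge to $z$, and hence so do the points $z_v$. Therefore $(u(v)|f(z))_o\to\infty$, and \eqref{convex} gives $\pi(u(z_i))\to f(z)$. By Lemma \ref{limit}(3), $F(z_i)\to f(z)$. Thus $F$ is continuous.

Conclusions (2) and (3) follow from Lemma \ref{limit}(2) and the quasiconvexity of hulls. For (1), fix $\lambda\in f(\Sph^k)$. Every vertex satisfies $(u(v)|\lambda)_o\ge T-\delta$. By \eqref{convex}, every interior point $z$ satisfies
\[ d(o,u(z))\ \ge\ (u(z)|\lambda)_o\ \ge\ T-E-A-2\delta . \]
Lemma \ref{limit}(3) and \eqref{four} now give $(F(z)|\lambda)_o\ge T-E-A-K-3\delta$. The same bound holds on $\Sph^k$, and so
\[ \diam_oF(\Ball^{k+1})\le 4e^{\varepsilon(E+A+K+3\delta)}\diam_of(\Sph^k). \qedhere \]
\end{proof}

The discs just constructed have cobounded interiors, so the theorem passes to many subspaces of the boundary.

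\begin{corollary}
Let $W\subset\partial\C$ be any subspace that contains the cobounded laminations. For $k\le\xi-2$, every $k$-sphere in $W$ bounds a disc in $W$ whose visual diameter is at most $D$ times that of the sphere.
\end{corollary}

\begin{proof}
A constant sphere bounds a constant disc. For any other sphere, apply parts (1) and (3) of Theorem \ref{discs}.
\end{proof}

\end{document}
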